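\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\poly}{poly}

\title{Bounded read without bounded depth: Polynomial-time hitting-sets\\
for read-$k$ formulas, and faster ones for occur-$k$ formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Agrawal, Saha, Saptharishi and Saxena constructed hitting-sets for
depth-$D$ occur-$k$ formulas of size $s$ in time $\poly(s^R)$, where
$R=(2k)^{2D\cdot2^D}$, in zero or large characteristic. We improve
their theorem in two ways.
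\begin{itemize}
\item For read-$k$ formulas we remove both the bound on the depth and
the condition on the characteristic. For every fixed $k\ge2$, over every
field, $n$-variate read-$k$ formulas have a hitting-set that is
constructible in time $n^{O(k^2\log k)}$.
\item For the full occur-$k$ model, with $k$ fixed, we lower the exponent to
$D^{O(1)}\cdot2^{O(\min\{D,\,\log\log s\}^2)}$.
\end{itemize}
At unbounded depth, the best earlier hitting-sets were quasi-polynomial
already for $k=2$, and they required either multilinearity or $k\le4$.
The first result also holds for constant-width read-$k$ oblivious
branching programs with an unknown order of the variables.
\end{abstract}

\section{Introduction}

Polynomial identity testing (PIT) asks whether an arithmetic circuit
computes the zero polynomial. A deterministic blackbox test for a class
of circuits is the same as a \emph{hitting-set}: a list of points on
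which no nonzero polynomial of the class vanishes everywhere. Small
hitting-sets exist for all small circuits \cite{HS80}, but we know how
to construct them only for restricted classes.

A natural restriction on a formula is that it be \emph{read-$k$}, that
is, each variable labels at most $k$ leaves. For constant $k$,
hitting-sets are known for the following models:
\begin{itemize}
\item read-once formulas and sums of $k$ of them, in polynomial time
\cite{SV15,MV18};
\item multilinear read-$k$ formulas, in time $n^{k^{O(k)}+O(k\log n)}$
\cite{AMV15};
\item constant-depth read-$k$ (indeed, occur-$k$) formulas, in polynomial
time, if the characteristic is zero or large \cite{ASSS16};
\item read-$2$ and read-$3$ formulas, in quasi-polynomial time
\cite{Pra19}, following the whitebox tests of \cite{MRS14};
\item read-$4$ formulas, in quasi-polynomial time, if the characteristic
is not $2$ or $3$ \cite{KS26}.
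\end{itemize}
The recent paper \cite{KST26} treats sums of high powers of such
formulas and discusses further work on bounded occurrence at depths four
and five. To our knowledge, no subexponential test was known for general
read-$5$ formulas, even in the whitebox setting.

\medskip\noindent\textbf{\large Our contribution -}
We show that bounded read alone suffices for polynomial-time blackbox
PIT. No assumption on depth, multilinearity or the field is needed. The
first step of the proof also applies to the richer occur-$k$ model of
\cite{ASSS16}, where it removes the doubly exponential dependence of the
exponent on the depth.

\subsection{Two hitting-sets}

Logarithms are to base $2$, and a subscript in $O_k(\cdot)$ shows what
the hidden constant may depend on. Time counts field operations. In
characteristic zero our points are rational, of bit-length polynomial in
the stated time. Over a small finite field they lie in an extension
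whose size is polynomial in the stated time.

\begin{theorem}\label{thm:read}
There is an absolute constant $c$ such that, for every $k\ge2$ and every
field, a hitting-set for $n$-variate read-$k$ formulas of arbitrary depth
can be constructed in time $O_k(n^{c\,k^2\log k})$.
\end{theorem}

It is convenient to prove this for a more general model.

\begin{definition}
A \emph{network} of width $w\ge2$ is a tree of maximum degree $3$. Each
edge has an index ranging over $[w]$, and each node carries a tensor with
one index per incident edge. An \emph{input} is a node of degree one,
labelled by a variable, whose entries are affine functions of that
variable. All other nodes are \emph{constant}: their entries are field
elements. The network computes the sum, over all values of the indices,
of the product of the selected entries. It is \emph{read-$k$} if each
variable labels at most $k$ inputs.
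\end{definition}

\begin{theorem}\label{thm:network}
There is an absolute constant $c$ such that, over every field, a
hitting-set for $n$-variate read-$k$ networks of width $w$ can be
constructed in time $O_m(n^{c\,m^2\log m})$, where $m=kw^2$.
\end{theorem}

Theorem~\ref{thm:read} follows from the case $w=2$. Make the formula
binary and let a wire of value $u$ carry the vector $(1,u)$. Both
$(1,u+v)$ and $(1,uv)$ are bilinear in $(1,u)$ and $(1,v)$, and a node
carrying $(0,1)$ reads off the output.

A network whose constant nodes form a path is an oblivious branching
program. So Theorem~\ref{thm:network} also covers read-$k$ oblivious
programs \cite{AFSSV18} of constant width with affine labels, in an
unknown order. These include read-once oblivious programs of constant
width and constant individual degree. For the latter, polynomial-size
hitting-sets were known for a known order in zero or large characteristic
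\cite{GKS17}, and quasi-polynomial ones for an unknown order
\cite{AGKS15}. (Those two results allow any individual degree.)

Our second result concerns the model of \cite{ASSS16} in its full
generality.

\begin{definition}[\cite{ASSS16}]
An \emph{occur-$k$ formula} is a tree of sum gates and power-product
gates $g_1^{e_1}\cdots g_l^{e_l}$. Its leaves are polynomials written as
sums of monomials, and no variable occurs in more than $k$ leaves. The
size includes the exponents and the sizes of the leaves. The depth is
two more than the number of layers of gates.
\end{definition}

\begin{theorem}\label{thm:occur}
For every $k$ there is a constant $c_k$ such that a hitting-set for
depth-$D$ occur-$k$ formulas of size $s\ge4$ in $n\le s$ variables can be
constructed in time $s^R$, where
\[
R=D^{c_k}\cdot 2^{c_k\min\{D,\ \log\log s\}^2},
\]
provided that the characteristic is zero or exceeds $s^R$.
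\end{theorem}

The exponent $(2k)^{2D\cdot2^D}$ of \cite{ASSS16} exceeds $s$ once
$D\ge\log\log s$. For fixed $k$, Theorem~\ref{thm:occur} gives time
$2^{s^{o(1)}}$ for every depth $D=s^{o(1)}$.

\subsection{Our ideas}

The argument of \cite{ASSS16} certifies that a substitution keeps a
polynomial nonzero by means of a Jacobian, and then treats the Jacobian
in the same way. The number of polynomials involved is squared in each
round. We avoid this by cutting the formula into parts and sorting the
variables by \emph{type}, the set of parts in which they occur. The
variables of one type act through at most $k$ parts. Substituting one
type at a time therefore needs only certificates that involve $k$ parts,
however many rounds have gone before. For networks we take as certificate
a determinant from Perron's dimension count for annihilating polynomials
(cf.\ \cite{Kay09}). Unlike the Jacobian, it works in every characteristic.

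Halving the parts in each round, as in the fragmentation of
\cite{AMV15}, takes $\log n$ rounds. A polynomial cost per round would
give only a quasi-polynomial bound. We instead build a curve $a(t)$ in
$O(\log n/\log\log n)$ stages, each of which multiplies its degree by
$\poly(\log n)$. Three observations make this possible.
\begin{enumerate}
\item It suffices to perturb a sparse random set of variables. The
conditions that this set must meet do not depend on the curve built so
far, so all stages can share $O(\log n)$ random bits.
\item We bound the \emph{order of vanishing} of the certificates at $t=0$,
rather than their degree in $t$. This order grows by only a constant
factor per round.
\item A polynomial treated at a given stage sees only
$(\log n)^{\epsilon}$ sampled variables, and in these it has a circuit of
linear size. For so few variables we can try all candidates for an
optimal hitting-set.
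\end{enumerate}

Several ingredients have precedents. The sampling is in the spirit of
iterated restrictions \cite{AW85} and of Clarkson's method \cite{Cla95}.
That a formula restricted to a few variables has few parameters underlies
Kalorkoti's lower bound \cite{Kal85}. Hitting-sets for few variables are
also the starting point of bootstrapping \cite{AGS19}. Slow growth of the
degree over many rounds is used in \cite{GKS17}, and orders of vanishing
along a curve are used, in a different way, in \cite{BLM26}.

\section{Preliminaries: Rank and sampling}

Enlarging the field only enlarges the class to be hit, so in the analysis
we take $\F$ to be algebraically closed. We identify the variable $x_i$
with $i\in[n]$ and write $x_S$ for the variables in $S$. The three lemmas
of this section are proved in Appendix~\ref{app:prel}.

\begin{lemma}[Rank]\label{lem:rank}
Let $\theta\subset\F[x]$ be finite. For $S\subseteq[n]$ let
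$\rk_\theta(S)$ be the transcendence degree of $\theta$ over
$\F(x_i:i\notin S)$. Then $\rk_\theta$ is the rank function of a matroid
on $[n]$. If the variables outside $S$ are given values in a field
$\mathbb K\supseteq\F$, the resulting polynomials have transcendence
degree at most $\rk_\theta(S)$ over $\mathbb K$.
\end{lemma}

An \emph{$(m,p)$-sample} is a union of $m$ independent random subsets of
$[n]$, each of which contains every element with probability $p$,
pairwise independently. We use the standard pairwise independent maps
$[n]\to[2^b]$, obtained by truncating affine maps of a field of
characteristic two. They need $O(b+\log n)$ random bits.

\begin{lemma}[Core]\label{lem:core}
Given a matroid of rank at most $m$ on $X\subseteq[n]$ and a threshold
$\sigma>0$, there is a \emph{core} $K\subseteq X$ with
$|X\setminus K|\le m\sigma$ such that, for every $p$, an $(m,p)$-sample
contains a basis of $K$ with probability at least $1-m/(p\sigma)$.
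\end{lemma}

\begin{fact}[Expander walks \cite{AKS87}]\label{fact:walk}
Given $b$ and $M\ge2$, one can list in time $\poly(2^b,M)$ a collection of
sequences, each consisting of $O(\log M)$ strings in $\{0,1\}^b$, with the
following property. For any $M$ subsets of $\{0,1\}^b$ of density at least
$3/4$, some sequence meets all of them.
\end{fact}

We also need a weak form of a theorem of Heintz and Schnorr \cite{HS80}.

\begin{lemma}[Small hitting-sets exist]\label{lem:hs}
There is an absolute constant $c_0$ with the following property. Let
$2\le\ell\le s$, and let $\mathcal V$ be the Zariski closure of the set of
$\ell$-variate polynomials of degree at most $s$ that have circuits of
size at most $s$. If $G\subset\F$ has $2^{s^{c_0}}$ elements, then some
$H\subseteq G^\ell$ with $|H|\le s+1$ hits every nonzero member of
$\mathcal V$.
\end{lemma}

\section{Hitting-set for bounded-read formulas of any depth}\label{sec:read}

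Fix a read-$k$ network of width $w$ that computes $F\ne0$. We may assume
that no two inputs are adjacent. We use the constants
\begin{gather*}
m=kw^2,\qquad N=(km)^m,\qquad e=mN^{m+1},\qquad \delta=ke,\qquad
E=(m^2kN+1)^m+1,\\
C=m\delta E^3,\qquad B=17k^2m,\qquad q=(B+1)^k,\qquad \Lambda=2(B+1)^{km}.
\end{gather*}
Each of them is at most $2^{O(m^2\log m)}$.

Let $\ord$ denote the $t$-adic order. For a polynomial in further
variables it is the least order of a coefficient, and $\ord0=\infty$. A
\emph{curve} is a tuple $a\in\F[t]^n$. For $W\subseteq[n]$, let
$\ord^a_Wf$ be the order of $f$ after the substitution $x_i=a_i$ for
$i\in W$, the other variables remaining indeterminates. Enlarging $W$
cannot decrease this order. We aim to construct a curve of polynomial
degree with $\ord^a_{[n]}F<\infty$.

\subsection{Certificates}

For polynomials $\theta_1,\dots,\theta_r$ and variables
$y=(y_1,\dots,y_r)$, form the matrix whose rows list the coefficients,
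with respect to $y$, of the $N^r$ products $\theta^\alpha$,
$\alpha\in\{0,\dots,N-1\}^r$. A \emph{certificate} for $(\theta,y)$ is an
$N^r\times N^r$ minor of this matrix. It is a polynomial in the remaining
variables. If the $\theta_i$ are algebraically independent over the field
of the remaining variables, then some certificate is nonzero.

\begin{lemma}[Certificates control the order]\label{lem:order}
Let $\kappa$ be a field, let $y=(y_1,\dots,y_r)$ with $r\le m$, and let
$u$ be any tuple of further variables. Let
$\theta_1,\dots,\theta_r,g\in\kappa[t][y,u]$ have transcendence degree at
most $r$ over $\kappa(t)$. Assume that in each $y_i$ the $\theta_j$ have
degree at most $k$ and $g$ has degree at most $\delta$. Then for every
certificate $J$ for $(\theta,y)$,
\[
\ord g|_{u=0}\ \le\ \ord g+C\cdot\ord J|_{u=0}.
\]
\emph{Proof: A continuity argument on valuations, see
Appendix~\ref{app:read}.}
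\end{lemma}

The point is that $C$ depends neither on the number of variables in $u$
nor on the degrees in them.

\subsection{The tree of states}

A \emph{segment} is a connected set of nodes with at most two edges
leaving it. Fixing the indices of those edges and contracting the segment
gives at most $w^2$ polynomials, its \emph{entries}.

\begin{lemma}[Splitting]\label{lem:split}
Let $\sigma\ge1$, and let a segment contain $l$ distinguished inputs. One
can delete constant nodes from it so that at most $1+4l/\sigma$ components
remain, each a segment with at most $\sigma$ distinguished inputs.\\
\emph{Proof: Greedy deletion, see Appendix~\ref{app:read}.}
\end{lemma}

Let $\cS$ be a set of at most $k$ disjoint segments. Choose a set $Y_0$ of
at most $m$ variables, and take all coefficients, with respect to
$x_{Y_0}$, of the entries of the members of $\cS$. Any polynomial of
degree at most $e$ over $\F$ in these coefficients is called an
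\emph{$\cS$-polynomial}. Its degree in each variable is at most $\delta$.
By the choice of $e$, every certificate formed from $r\le m$ entries of
members of $\cS$ and $r$ of the variables is an $\cS$-polynomial.

A \emph{state} is a pair $(W,\cS)$ with $W\subseteq[n]$, and its
\emph{size} is $|W|$. We arrange states in a rooted tree. The root is
$([n],\cS_0)$, where $\cS_0$ consists of the whole network, so $F$ is an
$\cS_0$-polynomial. States of size less than $4km$ have no children. For
every other state $(W,\cS)$ we fix the following data.
\begin{itemize}
\item \emph{Parts.} Apply Lemma~\ref{lem:split} to each member of $\cS$,
with $\sigma=|W|/(4km)$, distinguishing the inputs labelled by $W$. This
gives at most $k+16k^2m\le B$ segments, called parts.
\item \emph{Types.} The type of $x\in W$ is the set of parts containing an
input labelled $x$. A type $T$ has at most $k$ members, so there are at
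most $q$ types. Let $X_T\subseteq W$ be the set of variables of type $T$,
and let $\theta_T$ consist of the at most $m$ entries of the members of $T$.
\item \emph{Cores.} Let $K_T$ be a core of $X_T$ in the matroid
$\rk_{\theta_T}$, for the threshold $|W|/(4mq)$.
\end{itemize}
The state has two kinds of children:
\begin{enumerate}
\item for each type $T$, the state $(W_T,T)$, where $W_T$ is the set of
\emph{all} variables of $W$ that occur in a member of $T$;
\item for each set $M$ of at most $km$ parts, the state $(W^M,\cS)$, where
$W^M=W\setminus\bigcup_{T\cap M=\emptyset}K_T$.
\end{enumerate}
We have $|W_T|\le k\sigma\le|W|/2$. At most $km\sigma=|W|/4$ variables of
$W$ occur in members of $M$, and at most $|W|/4$ lie in no core. Hence
$|W^M|\le|W|/2$ too. A state has at most $\Lambda$ children, so the tree
has at most $\Lambda^{1+\log n}$ states. From now on, ``state'' refers to
a node of this tree. The tree depends on the network only, and not on
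any curve or sample.

\begin{lemma}[Descent]\label{lem:descent}
Let $a$ be a curve and $(W,\cS)$ a state of size at least $4km$. Let
$Z\subseteq[n]$ contain a basis of each of its cores. Suppose that
$\ord^a_{W'\setminus Z}f'\le\mu$ for every child $(W',\cS')$ and every
nonzero $\cS'$-polynomial $f'$. Then
$\ord^a_{W\setminus Z}f\le(1+Cq)\mu$ for every nonzero $\cS$-polynomial $f$.
\end{lemma}

\begin{proof}
Let $Y_0$ be the set used in the definition of $f$, and let $M$ consist of
the at most $km$ parts in which a variable of $Y_0$ occurs. First
substitute $a$ on $W^M\setminus Z$. By the hypothesis for the child
$(W^M,\cS)$, the order of $f$ is now at most $\mu$. It remains to
substitute on the sets $U=K_T\setminus Z$ with $T\cap M=\emptyset$. We do
this one type at a time, and show that each step adds at most $C\mu$.

The members of $T$ contain no variable of $Y_0$, and the other parts
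contain no variable of $X_T$. So $f$ is a polynomial in $\theta_T$ whose
coefficients do not involve $X_T$. Let $Y\subseteq Z$ be a basis of $K_T$
and $r=|Y|$. Choose $\theta_1,\dots,\theta_r\in\theta_T$ algebraically
independent over $\F(x_i:i\notin Y)$, and a nonzero certificate $J$ for
them and $x_Y$. Then $J$ is a $T$-polynomial, and the variables of $W$
that it involves lie in $W_T$. Thus $\ord^a_VJ\le\mu$ for every
$V\subseteq W\setminus Z$.

Carry out the earlier substitutions in $f$, $\theta_T$ and $J$. Let
$\kappa$ be the field generated over $\F$ by the unsubstituted variables
outside $Y\cup U$. By Lemma~\ref{lem:rank}, $\theta_T$ and $f$ together
have transcendence degree at most $\rk_{\theta_T}(Y\cup U)=r$ over
$\kappa(t)$. The change of variables $u=x_U-a_U$ preserves orders. By
Lemma~\ref{lem:order}, setting $u=0$ adds at most $C\mu$ to the order of $f$.
\end{proof}

\subsection{Building the curve}

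\noindent\textbf{Parameters -}
Let $h=\lfloor\log\log n/(c_1\log(2\Lambda))\rfloor$, where $c_1$ is a
large absolute constant, and let $\rho=2^h$. There are
$L=\lceil\log(n+1)/h\rceil$ stages, numbered $0,\dots,L-1$. Let $A$ and
$\beta$ be the least powers of two with
\[
A\ge32m^2q^2\Lambda^h,\qquad \beta\ge4mA^2\rho^2,
\qquad\text{and put }\ \ell=m\beta .
\]

Suppose that all but at most $\ell$ variables of an $\cS$-polynomial are
set to constants, that each remaining variable is replaced by an affine
function of one variable, and that the result is multiplied by a scalar.
We claim that it then has degree and circuit size at most some
$s=O_m(\ell)$. Its degree is at most $\delta\ell$. By interpolation in
$x_{Y_0}$, it is a polynomial of degree at most $e$ in $O_m(1)$ entries of
segments, each with at most $k\ell$ non-constant inputs. Contracting the
constant subtrees and the unbranched paths of such a segment leaves
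$O(k\ell)$ nodes, which proves the claim. Fix such an $s\ge\delta\ell$.

Since $s=O_m((2\Lambda)^{2h})=O_m((\log n)^{2/c_1})$, we can fix $c_1$ so
that $h\ge1$ and $s^{c_0+3}\le\log n$ for all $n\ge n_0(m)$. We assume that
$n$ is this large. For smaller $n$ a grid of side $k+1$ is a hitting-set
of size $O_m(1)$. Let $H\subset\F^\ell$ be as in Lemma~\ref{lem:hs}.

\medskip\noindent\textbf{Trials -}
Put $p_j=\min\{1,A/\rho^j\}$. A \emph{trial} is a string of $O(m\log n)$
bits. At stage $j$ we read it as $m$ independent seeds for pairwise
independent maps $\psi_1,\dots,\psi_m:[n]\to[\beta/p_j]$. These define the
$(m,p_j)$-sample
\[
Z=\{x:\ \psi_i(x)\le\beta\text{ for some }i\}.
\]
They also define a map $\pi:Z\to[m]\times[\beta]=[\ell]$, namely
$\pi(x)=(i,\psi_i(x))$ for the least such $i$.

Let $(W,\cS)$ be a state of size less than $\rho^{j+1}$. The trial is
\emph{good} for it at stage $j$ if
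\begin{enumerate}
\item[(a)] $\pi$ is injective on $Z\cap W$, and
\item[(b)] either $p_j=1$, or $Z$ contains a basis of every core of every
descendant of size at least $\rho^j$. Here a state counts as its own
descendant.
\end{enumerate}
If $p_j<1$ then $\rho^j>A\ge4km$, so the descendants in (b) do have cores.

Condition (a) fails with probability at most
$m(|W|p_j)^2/(2\beta)\le1/8$. Sizes halve along the tree, so at most
$\Lambda^h$ descendants are involved in (b). By Lemma~\ref{lem:core}, (b)
fails with probability at most $\Lambda^h\cdot q\cdot4m^2q/A\le1/8$.
Thus at least $3/4$ of the trials are good.

There are $n^{O(\log\Lambda)}$ pairs of a state and a stage.
Fact~\ref{fact:walk} therefore gives a list of $n^{O(m+\log\Lambda)}$
sequences of $O_m(\log n)$ trials, one of which contains a good trial for
every stage $j$ and every state of size less than $\rho^{j+1}$. Fix such a
sequence.

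\medskip\noindent\textbf{One stage -}
At stage $j$, each trial of the sequence and each point $z\in H$ give a
vector $v\in\F^n$, with $v_i=z_{\pi(i)}$ for $i\in Z$ and $v_i=0$
otherwise. Let $P=O_m(s\log n)$ be the number of pairs of a trial and a
point. Let $\Gamma_j$ be a curve of degree less than $P$ through all these
vectors.

For an integer $\mu\ge1$, call a curve $a$ \emph{$(j,\mu)$-good} if its
degree is at most $\mu$, and $\ord^a_Wf\le\mu$ for every state $(W,\cS)$
of size less than $\rho^j$ and every nonzero $\cS$-polynomial $f$.

\begin{lemma}[Lifting]\label{lem:lift}
Let $a$ be $(j,\mu)$-good, where $j<L$. Put $\omega=(1+Cq)^h\mu$ and
$d=(\delta\ell+1)P$. Then
\[
a'(t)=a(t^d)+t^{\omega d}\,\Gamma_j(t)
\]
is $(j+1,\mu')$-good, where $\mu'=(\delta\ell+2)\omega d$.
\end{lemma}

\begin{proof}
The bound on the degree is immediate. Let $(W,\cS)$ be a state of size
less than $\rho^{j+1}$ and $f$ a nonzero $\cS$-polynomial. Take a good
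trial from the sequence.

We first show that $\ord^a_{W\setminus Z}f\le\omega$. If $p_j=1$, then
$Z=[n]$ and this order is $0$. Otherwise, for each descendant $(W',\cS')$
of size less than $\rho^j$ and each nonzero $\cS'$-polynomial $f'$, we have
$\ord^a_{W'\setminus Z}f'\le\ord^a_{W'}f'\le\mu$. Every downward path
reaches such a descendant within $h$ steps. By (b),
Lemma~\ref{lem:descent} applies at all earlier states on the path, and
the bound follows.

Let $g(t,z)$ be obtained from $f$ by substituting $a_i$ for $x_i$ when
$i\in W\setminus Z$, and $a_i+t^\omega z_{\pi(i)}$ when $i\in W\cap Z$. By
(a), the second substitution renames, shifts and scales at most $\ell$
variables. Shifting preserves the order, and scaling adds at most
$\omega\delta\ell$. Hence $o:=\ord g\le(\delta\ell+1)\omega$.

Temporarily give the variables outside $W$ values in $\F$ that preserve
this order. At every nonzero value of $t$, the polynomial $t^{-o}g$ has
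degree and circuit size at most $s$. Its value at $t=0$ is therefore a
nonzero member of $\mathcal V$, and some point of $H$ hits it. So one of
the vectors $v$ satisfies $\ord_W^{a+t^\omega v}f\le o$.

Now substitute $a_i(t)+t^\omega\Gamma_{j,i}(\eta)$ for $x_i$, $i\in W$,
where $\eta$ is a new variable. Write the result as
$\sum_ib_i(\eta)t^i$, and let $i_0$ be least with $b_{i_0}\ne0$. Since
$\Gamma_j$ passes through $v$, we have $i_0\le(\delta\ell+1)\omega$. Each
factor $\Gamma_{j,i}(\eta)$ comes with a factor $t^\omega$, so
\[
\deg_\eta b_{i_0}\le(\delta\ell+1)(P-1)<d .
\]
Finally replace $(t,\eta)$ by $(t^d,t)$. The term with index $i_0$ becomes
a nonzero polynomial of $t$-degree less than $d(i_0+1)$, while all later
terms become divisible by $t^{d(i_0+1)}$. Thus
$\ord^{a'}_Wf<d(i_0+1)\le\mu'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:network}]
The zero curve is $(0,1)$-good, since only states with $W=\emptyset$ are
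concerned. Applying Lemma~\ref{lem:lift} $L$ times gives an $(L,\mu)$-good
curve $a$. For large $n$ each stage multiplies $\mu$ by at most
$(1+Cq)^h(\log n)^5$. We have $hL=O(\log n)$ and
$L\log\log n=O(\log\Lambda\cdot\log n)$, so
\[
\mu\le n^{O(\log(Cq)+\log\Lambda)}=n^{O(m^2\log m)} .
\]
The root has size $n<\rho^L$. Hence $F(a(t))$ is a nonzero polynomial, and
its degree is at most $kn\mu$. Any $kn\mu+1$ values of $t$ give a point
where $F$ does not vanish.

The curve is computed from $H$ and the sequence of trials alone. The
algorithm tries all candidates for both. There are at most
$2^{s^{c_0}\ell(s+1)}\le n$ candidates for $H$, and $n^{O(m+\log\Lambda)}$
for the sequence. It outputs $kn\mu+1$ points on each resulting curve.
\end{proof}

\section{Hitting-set for occur-$k$ formulas of large depth}\label{sec:occur}

Fix $k$, $D$ and $s$. Every leaf has sparsity and degree at most $s$, and
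every gate has degree at most $s^D$. The individual degrees are no longer
bounded, so we return to the Jacobian as certificate. Moreover a leaf
cannot be split, so derivatives of leaves accumulate from round to
round. We therefore keep the number of rounds small.

A \emph{piece} is a leaf, or a gate with a nonempty subset of its children
retained, together with their subtrees and exponents. Its \emph{height} is
that of the gate, leaves having height $0$. Pieces are \emph{disjoint} if
they share no leaf. Call a polynomial \emph{$S$-sparse} if its sparsity
and degree are both at most $S$. Put
\[
\tau_0=1,\quad S_0=s^D,\qquad
\tau_{j+1}=k(k+1)(\tau_j+k),\quad
S_{j+1}=\bigl((\tau_j+k+1)S_j\bigr)^{\tau_j+k+1}.
\]
For $j\ge1$ we have $\tau_j=2^{O_k(j)}$ and $S_j\le s^{D\cdot2^{O_k(j^2)}}$.

Let $\cC_j$ be the class of polynomials of degree at most $S_j$, over any
extension of $\F$, that can be written as
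\begin{equation}\label{eq:class}
f=\Phi(A_1,\dots,A_{\tau_j},g_1,\dots,g_b)
\end{equation}
with $b\le D\tau_j$. Here $\Phi$ is any polynomial, the $A_i$ are
$S_j$-sparse, and the $g_i$ are disjoint pieces of one depth-$D$ occur-$k$
formula of size at most $s$. These classes increase with $j$ and are closed under
setting variables to constants. The formulas to be hit lie in $\cC_0$.

Given a representation \eqref{eq:class}, the \emph{type} of a variable is
the set $T$ of pieces $g_i$ in whose leaves it occurs. There are at most
$(b+1)^k$ types. We give the variables of type $T$ the column matroid of
the Jacobian matrix of $\{A_1,\dots,A_{\tau_j}\}\cup T$. Its rank is at
most $\tau_j+k$.

\begin{lemma}[One type at a time]\label{lem:type}
Let $f$ be as in \eqref{eq:class}, with $\deg f\le S_j$ but $b$ arbitrary.
Let the characteristic be zero or greater than $S_j$. For each independent
set $Y$ of variables of type $T$ there is a polynomial $J\ne0$ with the
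following properties.
\begin{enumerate}
\item $J$ is a product of members of $\cC_{j+1}$. Each piece that these
use lies inside a member of $T$ and has smaller height than that member.
If $T$ is empty, $J$ is $S_{j+1}$-sparse.
\item Let $a$ be a point, over any extension field, with $J(a)\ne0$. Let
$U$ be a set of variables of type $T$ that is spanned by $Y$ and disjoint
from it, and let $V$ be disjoint from $Y\cup U$. If $f$ stays nonzero when
$a$ is substituted on $V$, it stays nonzero when $a$ is substituted on
$V\cup U$.
\end{enumerate}
\emph{Proof: Eliminate the sparse rows of the Jacobian, see
Appendix~\ref{app:occur}.}
\end{lemma}

A polynomial map $G$ \emph{hits} $f$ if $f\circ G\ne0$. We use two known
maps. Interpolating the hitting-set of Klivans and Spielman \cite{KS01}
gives a curve $\mathrm{KS}_S$, of degree and construction time
$\poly(n,S)$, that hits every nonzero $S$-sparse polynomial. The map
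$\mathrm{SV}_l$ of Shpilka and Volkovich \cite{SV15} has $2l$ variables
and degree at most $n$, and its image contains every vector with at most
$l$ nonzero coordinates. Consequently, if $f$ stays nonzero when $G$ is
substituted on all but at most $l$ variables, then $G+\mathrm{SV}_l$ hits $f$.
Maps that we combine always use disjoint variables.

\begin{proof}[Proof of Theorem~\ref{thm:occur}]
A hitting map with $v$ variables and degree $d$ yields a hitting-set of
size $(ds^D+1)^v$, the image of a grid. We give two maps, one for each
term of the minimum.

\medskip\noindent\textbf{Recursion on the height -}
Let $l=(D\tau_D+1)^k(\tau_D+k)$. Put $G_{-1}=\mathrm{KS}_{S_{D+1}}$ and
$G_i=G_{i-1}+\mathrm{SV}_l$ for $0\le i\le D$. We claim that $G_i$ hits
every nonzero $f\in\cC_{D-i}$ whose pieces have height less than $i$.

Choose a basis in each type. These bases contain at most $l$ variables in
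total. By part 1 of Lemma~\ref{lem:type}, $G_{i-1}$ hits the polynomial
$J$ of each basis: for $i=0$ because $J$ is sparse, and for $i>0$ by
induction. By part 2, applied type by type, $f$ stays nonzero when
$G_{i-1}$ is substituted outside the bases. This proves the claim.

The map $G_D$ hits $\cC_0$. It has $2^{O_k(D)}$ variables and degree
$\poly(S_{D+1})$, which gives $R=2^{O_k(D^2)}$.

\medskip\noindent\textbf{Recursion on the number of variables -}
Let $\epsilon=1/(8k)$, $n_i=s^{(1-\epsilon)^i}$ and
$L=\lceil8k\log\log s\rceil$, so that $n_L\le2$. Put
$\tau=\tau_L+k=(\log s)^{O_k(1)}$ and $n^*=(c'D\tau)^{4k+6}$, where $c'$ is
a large integer depending on $k$. We construct maps $G_i$ such that $G_i$
hits every nonzero $f\in\cC_i$ whose pieces together involve at most $n_i$
variables.

For the least $i$ with $n_i\le n^*$, take
$G_i=\mathrm{KS}_{S_{L+1}}+\mathrm{SV}_{n^*+\tau}$. This works by
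Lemma~\ref{lem:type} for the empty type. We leave unsubstituted a basis of
that type and all the variables of the pieces.

For smaller $i$, we first refine the pieces of $f$. The \emph{weight} of a
piece or gate is the number of pairs consisting of one of its leaves and a
variable of that leaf. The pieces of $f$ have total weight at most $kn_i$.
Let $\sigma=n_{i+1}/(2k)$. Regard each piece as a formula, and call a node
of it \emph{heavy} if its weight exceeds $\sigma$, and \emph{light}
otherwise. There are at most $Dkn_i/\sigma$ heavy nodes. Group the light
children of each heavy gate into pieces of weight at most $2\sigma$, all
but at most one of weight more than $\sigma$. These new pieces, the heavy
leaves and the light original pieces give a representation
\eqref{eq:class} of $f$ with $b=O_k(D\tau n_i^\epsilon)$. The number of
types is thus at most some $q=O_k((D\tau)^kn_i^{1/8})$ that does not
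depend on $f$.

Every piece of positive height now involves at most $2\sigma$ variables.
So, for each $J$ from Lemma~\ref{lem:type}, the pieces of any factor
involve at most $2k\sigma=n_{i+1}$ variables. Hence $G_{i+1}$ hits $J$.

Choose a core in each type, with threshold $n_{i+1}/(q\tau)$. The set $V$
of variables in no core has at most $n_{i+1}$ elements. Let $Z$ be a
$(\tau,p)$-sample, where $p$ is a power of two with
$4q^2\tau^2\le p\,n_{i+1}<8q^2\tau^2$. The expected number of variables of
the pieces that lie in $Z$ is at most
\[
\tau p\,n_i\le8q^2\tau^3n_i^\epsilon
=O_k\bigl((D\tau)^{2k+3}n_i^{3/8}\bigr)\le n_{i+1}/4,
\]
because $n_i>n^*$ and $n_{i+1}\ge n_i^{7/8}$. In particular $p\le1$. By
Lemma~\ref{lem:core}, $Z$ contains a basis of every core with probability
at least $3/4$. By Markov's inequality, some outcome $Z$ has this property
and also contains at most $n_{i+1}$ variables of the pieces. Let $\chi$ be
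a curve through the indicator vectors of all $s^{O(\tau)}$ outcomes, and set
\[
G_i=(1-\chi)\,G_{i+1}+\chi\,G'_{i+1}.
\]
Here products are coordinatewise and $G'_{i+1}$ is a fresh copy of $G_{i+1}$.

To see that $G_i$ hits $f$, specialize $\chi$ to the outcome $Z$ found
above. View $f$, in its original representation, as a polynomial in
$x_{V\setminus Z}$ over the field of the other variables. It lies in
$\cC_{i+1}$ and has at most $n_{i+1}$ variables, so it stays nonzero when
$G_{i+1}$ is substituted on $V\setminus Z$. By Lemma~\ref{lem:type},
applied core by core, it stays nonzero when $G_{i+1}$ is substituted on
all variables outside $Z$. The result lies in $\cC_{i+1}$ over an
extension field, and its pieces involve at most $n_{i+1}$ variables. So
$G'_{i+1}$ hits it.

The map $G_0$ hits $\cC_0$. It has $O(2^L(n^*+\tau))=(D\log s)^{O_k(1)}$
variables and degree at most $\poly(S_{L+1})+Ls^{O(\tau)}$. This gives
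$R=D^{O_k(1)}\cdot2^{O_k((\log\log s)^2)}$.

In both constructions $s^R$ exceeds every $S_j$ used, so the condition on
the characteristic in Lemma~\ref{lem:type} is met.
\end{proof}

\section{Conclusion}

The table compares the running times for fixed $k\ge2$.

\begin{center}\small
\begin{tabular}{|l|l|l|}\hline
\textbf{Model}&\textbf{Previous best}&\textbf{This paper}\\\hline
read-$k$, $k\le4$&quasi-polynomial \cite{Pra19,KS26}&polynomial, any field\\
multilinear read-$k$&$n^{k^{O(k)}+O(k\log n)}$ \cite{AMV15}&$n^{O(k^2\log k)}$, any field\\
read-$k$, depth $D$&$n^{2^{O_k(D2^D)}}$ \cite{ASSS16}&$n^{O(k^2\log k)}$, any field, any $D$\\
occur-$k$, depth $D$&$s^R$, $R=2^{O_k(D2^D)}$ \cite{ASSS16}&
$R=D^{O_k(1)}2^{O_k(\min\{D,\log\log s\}^2)}$\\\hline
\end{tabular}
\end{center}

Theorem~\ref{thm:read} settles polynomial-time blackbox PIT for
bounded-read formulas. For occur-$k$ formulas we fall short of the
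corresponding statement, which would be time polynomial in the size and
the degree, at every depth and over every field. The obstacles are that
Lemma~\ref{lem:order} needs bounded individual degree, and that a sparse
leaf cannot be split into segments of bounded width.

Both results are meant for fixed $k$. The constant factor in
Theorem~\ref{thm:read} grows very quickly with $k$, and for fixed $D$ and
growing $k$ the exponent of \cite{ASSS16} is smaller than that of
Theorem~\ref{thm:occur}. It would be interesting to obtain time
$n^{\poly(k)}$ uniformly in $k$.

\begin{thebibliography}{AFSSV18}\small
\bibitem[AFSSV18]{AFSSV18} M.~Anderson, M.~A.~Forbes, R.~Saptharishi, A.~Shpilka, B.~L.~Volk.
Identity testing and lower bounds for read-$k$ oblivious algebraic branching programs.
\emph{ACM Trans. Comput. Theory} 10, 2018.
\bibitem[AGKS15]{AGKS15} M.~Agrawal, R.~Gurjar, A.~Korwar, N.~Saxena.
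Hitting-sets for ROABP and sum of set-multilinear circuits. \emph{SIAM J. Comput.} 44, 2015.
\bibitem[AGS19]{AGS19} M.~Agrawal, S.~Ghosh, N.~Saxena.
Bootstrapping variables in algebraic circuits. \emph{PNAS} 116, 2019.
\bibitem[AKS87]{AKS87} M.~Ajtai, J.~Koml\'os, E.~Szemer\'edi.
Deterministic simulation in LOGSPACE. \emph{STOC}, 1987.
\bibitem[AMV15]{AMV15} M.~Anderson, D.~van Melkebeek, I.~Volkovich.
Deterministic polynomial identity tests for multilinear bounded-read formulae.
\emph{Comput. Complexity} 24, 2015.
\bibitem[ASSS16]{ASSS16} M.~Agrawal, C.~Saha, R.~Saptharishi, N.~Saxena.
Jacobian hits circuits: Hitting sets, lower bounds for depth-$D$ occur-$k$ formulas and
depth-$3$ transcendence degree-$k$ circuits. \emph{SIAM J. Comput.} 45, 2016. arXiv:1111.0582.
\bibitem[AW85]{AW85} M.~Ajtai, A.~Wigderson.
Deterministic simulation of probabilistic constant depth circuits. \emph{FOCS}, 1985.
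\bibitem[BLM+26]{BLM26} S.~Bhardwaj, F.~Lakhani, P.~Mukhopadhyay, R.~Saptharishi, P.~Shastri, A.~K.~Sinhababu.
Hitting sets from derivations: Waring rank and noncommutative ABPs. arXiv:2609.34436, 2026.
\bibitem[Cla95]{Cla95} K.~L.~Clarkson.
Las Vegas algorithms for linear and integer programming when the dimension is small.
\emph{J. ACM} 42, 1995.
\bibitem[GKS17]{GKS17} R.~Gurjar, A.~Korwar, N.~Saxena.
Identity testing for constant-width, and any-order, read-once oblivious arithmetic branching programs.
\emph{Theory of Computing} 13, 2017.
\bibitem[HS80]{HS80} J.~Heintz, C.-P.~Schnorr.
Testing polynomials which are easy to compute. \emph{STOC}, 1980.
\bibitem[Kal85]{Kal85} K.~Kalorkoti.
A lower bound for the formula size of rational functions. \emph{SIAM J. Comput.} 14, 1985.
\bibitem[Kay09]{Kay09} N.~Kayal. The complexity of the annihilating polynomial. \emph{CCC}, 2009.
\bibitem[KS01]{KS01} A.~Klivans, D.~Spielman.
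Randomness efficient identity testing of multivariate polynomials. \emph{STOC}, 2001.
\bibitem[KS26]{KS26} N.~Kaplan, A.~Shpilka.
Polynomial identity testing for read-$4$ arithmetic formulas. \emph{CCC}, 2026. ECCC TR26-076.
\bibitem[KST26]{KST26} N.~Kaplan, A.~Shpilka, Y.~Tal.
PIT and reconstruction for sums of powers. arXiv:2611.07106, 2026.
\bibitem[MRS14]{MRS14} M.~Mahajan, B.~V.~R.~Rao, K.~Sreenivasaiah.
Monomials, multilinearity and identity testing in simple read-restricted circuits.
\emph{Theoret. Comput. Sci.} 524, 2014.
\bibitem[MV18]{MV18} D.~Minahan, I.~Volkovich.
Complete derandomization of identity testing and reconstruction of read-once formulas.
\emph{ACM Trans. Comput. Theory} 10, 2018.
\bibitem[Pra19]{Pra19} G.~Prakriya. Doctoral thesis, University of Wisconsin--Madison, 2019.
\bibitem[SV15]{SV15} A.~Shpilka, I.~Volkovich.
Read-once polynomial identity testing. \emph{Comput. Complexity} 24, 2015.
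\end{thebibliography}

\appendix
\section{Deferred proofs}

\subsection{Preliminaries: Rank and sampling}\label{app:prel}

\begin{proof}[Proof of Lemma~\ref{lem:rank}]
Let $r$ be the rank function of the algebraic matroid of $x_1,\dots,x_n$
over $\F(\theta)$, and write $\bar S=[n]\setminus S$. Since
$r([n])=n-\trdeg_\F\theta$,
\[
\rk_\theta(S)=\trdeg_\F\theta+r(\bar S)-|\bar S|=|S|+r(\bar S)-r([n]).
\]
This is the rank function of the dual matroid.

For the second claim, take any $\rk_\theta(S)+1$ members of $\theta$. Some
finite set of monomials in them is linearly dependent over
$\F(x_{\bar S})$. So the matrix of their coefficients with respect to
$x_S$ does not have full row rank. This remains true after specializing
$x_{\bar S}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:core}]
Start with $K=X$. If a subset of $K$ of smaller rank spans all but at most
$\sigma$ elements of $K$, replace $K$ by the set of its elements so
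spanned, and repeat. The rank drops each time, so at most $m\sigma$
elements are lost.

Now expose the $m$ random sets in turn. If the elements of $K$ sampled so
far do not span $K$, more than $\sigma$ elements of $K$ lie outside their
span. By Chebyshev's inequality, the next set misses all of these with
probability at most $1/(p\sigma)$. If it does not miss them, the rank
increases. A union bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hs}]
There are $2^{\poly(s)}$ circuits of size at most $s$ with unspecified
constants. For each of them, the part of the output of degree at most $s$
is a polynomial function, of degree at most $2^s$, of at most $s$
constants. So $\mathcal V$ lies in a variety of dimension at most $s$
whose components have total degree $2^{\poly(s)}$.

Choose a nonzero polynomial in each component other than $\{0\}$. For a
suitable $c_0$ their product has degree less than $|G|$, so it is nonzero
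at some point $z\in G^\ell$. Put $z$ into $H$, and intersect the variety
with the hyperplane of polynomials that vanish at $z$. Every component
other than $\{0\}$ drops in dimension or disappears. By B\'ezout's
inequality the total degree does not grow. After $s+1$ such steps no
nonzero polynomial remains.
\end{proof}

\subsection{Hitting-set for bounded-read formulas of any depth}\label{app:read}

\begin{proof}[Proof of Lemma~\ref{lem:order}]
If $r=0$, then $g$ is algebraic over $\kappa(t)$ and does not depend on
$u$. So assume $r\ge1$, $g\ne0$ and $\mu:=\ord J|_{u=0}<\infty$. Put
$\phi=\theta|_{u=0}$. By Cramer's rule, every polynomial $Q$ over
$\kappa(t)$ in $r$ variables, of individual degree less than $N$, satisfies
\begin{equation}\label{eq:cramer}
\ord Q(\phi)\le\ord Q+\mu .
\end{equation}

\emph{Step 1: polynomials with independent residues.}
The $\kappa(t)$-span of the products $\phi^\alpha$,
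$\alpha\in\{0,\dots,N-1\}^r$, has dimension $N^r$. Consider the free
$\kappa[t]$-module of polynomials in $y$ of individual degree less than
$rkN$. Its intersection with that span is a saturated submodule, hence a
direct summand. So the reduction of this intersection modulo $t$ is a
subspace of $\kappa[y]$ of dimension $N^r$.

In a fixed monomial order, the elements of this subspace have $N^r$
distinct leading exponents, all in $\{0,\dots,rkN-1\}^r$. A proper
subspace of $\mathbb Q^r$ contains at most $(rkN)^{r-1}<N^r$ points of
this box. Hence some $r$ elements have linearly independent leading
exponents, and these elements are algebraically independent over $\kappa$.

Lifting them gives polynomials $Q_1,\dots,Q_r$ over $\kappa[t]$, of
individual degree less than $N$ and order $0$, such that the lowest
$t$-coefficients of $Q_1(\phi),\dots,Q_r(\phi)$ are algebraically
independent. Put $o_i=\ord Q_i(\phi)$ and $\xi_i=Q_i(\theta)$. By
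\eqref{eq:cramer}, $0\le o_i\le\mu$. Let $S$ be a nonzero $r$-variate
polynomial over $\kappa[t]$, of any degree, with coefficients $S_\alpha$.
The lowest terms of $S(\xi)|_{u=0}$ cannot cancel, so
\begin{equation}\label{eq:any}
\ord S(\xi)|_{u=0}=\min_\alpha\Bigl(\ord S_\alpha+\sum_i\alpha_io_i\Bigr)
\le\ord S+\mu\deg S .
\end{equation}

\emph{Step 2: a relation of bounded degree.}
Consider the monomials in $\xi_1,\dots,\xi_r,g$ of degree less than
$\delta E$ in each $\xi_i$ and less than $E$ in $g$. There are
$(\delta E)^rE$ of them. Each has degree less than $\delta E(m^2kN+1)$ in
every $y_i$. Since $E>(m^2kN+1)^r$, their restrictions to $u=0$ are
linearly dependent over $\kappa(t)$.

Restriction to $u=0$ maps the domain $\kappa(t)[\theta,g]$, of
transcendence degree at most $r$, onto a domain of transcendence degree at
least $r$, by \eqref{eq:any}. It is therefore injective, and the dependence
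holds before restriction too. We get a relation
\[
\sum_{j<E}\Psi_j(\xi)\,g^j=0,
\]
where the $\Psi_j$ are polynomials over $\kappa[t]$ of degree at most
$m\delta E$, not all zero.

\emph{Step 3: continuity.}
For real $\lambda\ge0$ define the valuation
\[
\nu_\lambda\Bigl(\sum c_{\alpha\gamma}(t)\,y^\alpha u^\gamma\Bigr)
=\min\bigl(\ord c_{\alpha\gamma}+\lambda|\gamma|\bigr).
\]
On a fixed nonzero polynomial it is continuous and nondecreasing in
$\lambda$. At $\lambda=0$ it equals the order, and as $\lambda\to\infty$
it tends to the order of the restriction to $u=0$, which may be infinite.
By \eqref{eq:any}, for each $\Psi_j\ne0$ and every $\lambda$,
\[
\ord\Psi_j\le\nu_\lambda(\Psi_j(\xi))\le\ord\Psi_j+m\delta E\mu .
\]
In a vanishing sum the least valuation is attained at least twice. So for
each $\lambda$ there are $i<j$, with $\Psi_i$ and $\Psi_j$ nonzero, such that
\[
\Bigl|\nu_\lambda(g)-\frac{\ord\Psi_i-\ord\Psi_j}{j-i}\Bigr|\le m\delta E\mu .
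\]
The image of the continuous function $\lambda\mapsto\nu_\lambda(g)$ is an
interval. It is covered by fewer than $E^2/2$ intervals of length
$2m\delta E\mu$, so its length is at most $m\delta E^3\mu=C\mu$. Letting
$\lambda\to\infty$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
A segment with no constant node is a single input, and there is nothing
to do. Otherwise root the segment at a constant node. While more than
$\sigma$ distinguished inputs remain, take a lowest node that has more
than $\sigma$ of them in its remaining subtree. This node is constant,
since $\sigma\ge1$. Delete it and set its subtree aside. At most
$l/\sigma$ nodes are deleted, and every component has at most $\sigma$
distinguished inputs.

Now take the least subtree of the network that contains the deleted nodes
and the at most two outside neighbours of the segment. It has at most
$l/\sigma+2$ leaves, and so at most $l/\sigma$ nodes of degree three.
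Delete these as well. A component with three leaving edges would contain
such a node, so all components are segments. Each deletion increases the
number of components by at most two.
\end{proof}

\subsection{Hitting-set for occur-$k$ formulas of large depth}\label{app:occur}

\begin{proof}[Proof of Lemma~\ref{lem:type}]
Restrict the Jacobian matrix of $\{A_1,\dots,A_{\tau_j}\}\cup T$ to the
columns $Y$. Call a row \emph{sparse} if it belongs to some $A_i$ or to a
leaf in $T$. Take a maximal independent set of sparse rows, and columns
$Y_1\subseteq Y$ on which they have a nonzero maximal minor $\Delta$. (An
empty determinant is $1$.) Extend these rows to a row basis by pieces of
positive height, say $g_1,\dots,g_r$, where $r\le k$. Let $J_0\ne0$ be the
resulting $|Y|\times|Y|$ minor, and put $J=\Delta^rJ_0$.

\emph{Part 1.} The polynomial $\Delta$ is $S_{j+1}$-sparse, and $J=\pm\Delta$
if $r=0$. So let $r\ge1$. For $y\in Y\setminus Y_1$ and a polynomial $g$,
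let $\mathcal D_yg$ be the Jacobian determinant of the chosen sparse rows
and $g$, on the columns $Y_1\cup\{y\}$. Then $\mathcal D_y$ is a
derivation that kills every polynomial free of $x_Y$. The Schur complement
formula gives
\[
J=\pm\Delta\cdot\det(\mathcal D_yg_i)_{i\le r,\ y\in Y\setminus Y_1}.
\]

Inside $g_1,\dots,g_r$, mark the at most $k|Y|$ leaves that contain a
variable of $Y$, and all their ancestors. At each marked gate the unmarked
children, if any, form a piece free of $x_Y$. These pieces are disjoint,
and there are at most $Dk|Y|\le D\tau_{j+1}$ of them. By the chain rule,
every $\mathcal D_yg_i$ is a polynomial in these pieces, the marked leaves
$P$, and the polynomials $\mathcal D_yP$. There are at most
$k|Y|(k+1)\le\tau_{j+1}$ polynomials $P$ and $\mathcal D_yP$. All are
$S_{j+1}$-sparse, because $\mathcal D_yP$ is a determinant of order at
most $\tau_j+k+1$ with $S_j$-sparse entries.

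The piece formed at the top gate of $g_i$ is handled as in \cite{ASSS16}.
If that gate is a sum, the piece does not appear in row $i$. If it is a
power-product, the piece factors out of row $i$, and is itself a product
of powers of children of $g_i$. All other pieces already have smaller
height than $g_i$. The remaining determinant has degree at most
$k(\tau_j+k+1)S_j\le S_{j+1}$, so it lies in $\cC_{j+1}$.

\emph{Part 2.} For $x\in U$, column $x$ of the Jacobian matrix is spanned
by the columns $Y$. The pieces outside $T$ are free of all these
variables. So Cramer's rule and the chain rule give
\[
J\cdot\partial_xf=\sum_{y\in Y}c_{x,y}\,\partial_yf
\]
for some polynomials $c_{x,y}$. Substitute $a$ on $V$. Let $o$ be the least
total degree in $x_U-a_U$ of a term of $f$, and suppose that $o\ge1$. Then
every term on the right has degree at least $o$ in $x_U-a_U$. By the
assumption on the characteristic, some $\partial_xf$ with $x\in U$ has
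least degree exactly $o-1$. Since $J(a)\ne0$, the same holds for
$J\cdot\partial_xf$. This is a contradiction, so $o=0$, as required.
\end{proof}

\end{document}
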